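\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}

\title[Ricci curvature and the fundamental group at infinity]{Nonnegative Ricci curvature, the fundamental group at infinity, and contractible manifolds}
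\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which contractible manifolds support complete metrics of nonnegative Ricci curvature. We show that, in every dimension and with no assumption on volume growth, a tame end of a manifold with nonnegative Ricci curvature has virtually polycyclic fundamental group. If the manifold is contractible, this group has a nilpotent subgroup whose index is bounded in terms of the dimension. It follows that in each dimension at least six some contractible manifolds support uniformly positive scalar curvature but not nonnegative Ricci curvature. We also obtain characterizations of Euclidean space. The proof rests on two further results: some asymptotic cone has essential dimension at most the order of volume growth, and every $\RCD$ space of essential dimension two is a topological surface.
\end{abstract}
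\maketitle

\section{Introduction}

A long-standing aim of Riemannian geometry is to recognize Euclidean space from the sign of its curvature. By Gromoll--Meyer \cite{GM}, an open manifold\footnote{Riemannian manifolds are smooth and connected. An open manifold is non-compact and has no boundary.} with a complete metric of positive sectional curvature is diffeomorphic to $\bR^n$. By Schoen--Yau \cite{SY} and Liu \cite{Liu}, the only contractible 3-manifold with a complete metric of nonnegative Ricci curvature is $\bR^3$.

In higher dimensions, an open contractible manifold is homeomorphic to $\bR^n$ exactly when it is simply connected at infinity \cite{Stallings,Freedman}. The basic topological consequence of $\Ric\geq0$ is the theorem of Milnor \cite{Milnor} and Gromov \cite{Gromov} that finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent. This says nothing when $M$ is contractible, which leads to two questions.
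\begin{enumerate}[label=\Roman*.]
\item Which contractible manifolds support a complete metric with $\Ric\geq 0$? Are there obstructions that do not come from scalar curvature?
\item Is there a Milnor--Gromov theorem for the fundamental group \emph{at infinity}?
\end{enumerate}

For scalar curvature, the analog of Question I has been studied intensively. You--Zhang \cite{YZ} showed that a complete contractible 3-manifold with nonnegative scalar curvature is $\bR^3$. Now let $M$ be the interior of a compact contractible manifold $X^n$, and suppose that $M$ has a complete metric of uniformly positive scalar curvature. Chodosh--M\'aximo--Mukherjee \cite{CMM} proved that $M$ is homeomorphic to $\bR^4$ if $n=4$. Sweeney \cite{Sw1} proved that $M$ is diffeomorphic to $\bR^5$ if $n=5$ and $\pi_3(X,\partial X)=0$. For $n\geq6$ there are non-Euclidean examples, due to J.~Deng \cite{JDeng} and Sweeney \cite{Sw2}.

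For Ricci curvature, the results we know of above dimension three need further geometric hypotheses. An--Yoon \cite{AY} showed that a contractible 4-manifold with $\Ric\geq0$ and Euclidean volume growth is homeomorphic to $\bR^4$. Sweeney \cite[Theorem B]{Sw2} showed that $M=\inte X$ is diffeomorphic to $\bR^n$ if $n\in\{6,7\}$, $\pi_3(X,\partial X)=0$, $\Ric\geq0$, and the biRicci curvature has a positive lower bound of quadratic decay with a large enough constant.

We answer Question II for tame ends in all dimensions. An end is \emph{tame} if it has a closed neighborhood homeomorphic to $\Sigma\times[0,\infty)$, where $\Sigma$ is a closed connected manifold. The fundamental group of the end is then $\pi_1(\Sigma)$.

\begin{mainthm}\label{main}
For each $n\geq3$ there is a constant $C(n)$ with the following property. Let $M^n$ be a complete manifold with $\Ric\geq0$, and let $\Gamma$ be the fundamental group of a tame end of $M$. Then $\Gamma$ has a normal subgroup $\Gamma_0$ such that
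\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Gamma_0$ contains a finitely generated nilpotent subgroup of index at most $C(n)$, and
\item $\Gamma/\Gamma_0$ is cyclic or dihedral \emph{(}finite or infinite\emph{)}.
\end{enumerate}
In particular, $\Gamma$ is virtually polycyclic.
\end{mainthm}

\begin{remark}
Every finitely generated torsion-free nilpotent group occurs as $\Gamma$, by Wei's metrics \cite{Wei} on products of nilmanifolds with $\bR^k$. The proof allows $\Gamma_0\neq\Gamma$ only when $M$ has a two-dimensional asymptotic cone. We do not decide whether $\Gamma$ is always virtually nilpotent, and we do not treat ends that are not tame.
\end{remark}

For contractible manifolds the quotient in (ii) is trivial, and we obtain the following obstruction in the direction of Question I.

\begin{maincor}\label{contractible}
Let $M$ be the interior of a compact contractible manifold $X^n$, $n\geq 3$. If $M$ supports a complete metric with $\Ric\geq0$, then $\pi_1(\partial X)$ has a nilpotent subgroup of index at most $C(n)$. In particular, if $\pi_1(\partial X)$ has no proper subgroup of index at most $C(n)$, then $M$ is homeomorphic to $\bR^n$, and diffeomorphic to $\bR^n$ when $n\neq4$.
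\end{maincor}

\begin{remark}
For each $n\geq6$, Sweeney \cite[Theorem C]{Sw2} constructs a compact contractible $n$-manifold whose interior has a complete metric of uniformly positive scalar curvature. The fundamental group of its boundary is the Higman group, which is infinite and has no proper subgroup of finite index. By Corollary~\ref{contractible}, this interior has no complete metric with $\Ric\geq0$. Thus $\Ric\geq 0$ is obstructed on contractible manifolds where uniformly positive scalar curvature is not.
\end{remark}

The next corollary is the Ricci curvature counterpart of \cite[Theorem A]{Sw1}. It also removes the biRicci hypothesis from \cite[Theorem B]{Sw2}.

\begin{maincor}\label{lowdim}
Let $M$ be the interior of a compact contractible manifold $X^n$, where $n\in\{5,6,7\}$ and $\pi_3(X,\partial X)=0$. If $M$ supports a complete metric with $\Ric\geq0$, then $M$ is diffeomorphic to $\bR^n$.
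\end{maincor}

The proof of Theorem~\ref{main} uses two results about collapsed limit spaces, which we have not found in the literature. The terminology is recalled in Section~\ref{rcd}.

\begin{mainthm}\label{growth}
Let $M$ be a complete open manifold with $\Ric\geq0$, and let $o\in M$. Then $M$ has an asymptotic cone whose essential dimension is at most
\[
\liminf_{R\to\infty}\frac{\log\vol B(o,R)}{\log R}.
\]
\end{mainthm}

\begin{mainthm}\label{surface}
An $\RCD(K,N)$ space, $N<\infty$, of essential dimension two is a topological surface, possibly with boundary.
\end{mainthm}

\subsection{Fundamental groups and limit spaces under Ricci curvature bounds}
We place these statements among earlier results and record the sources of the ideas we use.

\subsubsection{Fundamental groups}
Kapovitch--Wilking \cite{KW} made the Milnor--Gromov theorem local and uniform, and their Margulis lemma is the source of the nilpotent subgroup in Theorem~\ref{main}. Finite generation of $\pi_1(M)$ itself can fail, by Bru\`e--Naber--Semola \cite{BNS}. On the topology near infinity, Shen--Sormani \cite{ShS} determined the homology in codimension one. Bru\`e--Pigati--Semola \cite{BPS} described the cross-sections at infinity of 4-manifolds with Euclidean volume growth. The difficulty in Question II is that the universal cover of an end is incomplete, so Milnor's volume comparison is not available on it.

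\subsubsection{Limit spaces}
Ye \cite{Ye} asked whether the order of volume growth bounds the dimension of some asymptotic cone. He proved such a bound, for the box dimension, when the asymptotic cones are metric cones. Theorem~\ref{growth} gives the bound for the essential dimension without that assumption. Its proof adapts Blachman's proof \cite{Blachman} of Stam's inequality \cite{Stam} to the heat kernel of $M$.

For $N=2$, Theorem~\ref{surface} follows from Lytchak--Stadler \cite{LS}. Its analog fails in every higher essential dimension, by Hupp--Naber--Wang \cite{HNW} and Zhou \cite{Zhou}. Our proof combines the continuity of tangent cones along geodesics, due to Colding--Naber \cite{CN} and Q.~Deng \cite{QDeng}, with Claytor's planarity criterion \cite{Claytor}.

\bigskip

Section~\ref{prelims} gathers the topological and geometric tools, and Section~\ref{proofs} contains the proofs. The argument for Theorem~\ref{main} divides into three cases. If some asymptotic cone is one-dimensional, the Margulis lemma applies directly. If some asymptotic cone is two-dimensional, Theorem~\ref{surface} shows that $\Gamma$ acts on a connected 1-manifold, up to short loops. Otherwise Theorem~\ref{growth} gives almost cubic volume growth. In that case, bounded harmonic functions on the cover of the end satisfy a gradient estimate that replaces the missing volume comparison.

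\section{Preliminaries}\label{prelims}

Throughout, $(M^n,g)$ is complete and open with $\Ric\geq0$. We fix $o\in M$ and write $r=d(o,\cdot)$ and $V(t)=\vol B(o,t)$. Constants written $C_n$ depend only on $n$, those written $C_M$ may depend on the fixed data, and both may change from line to line.

When a tame end is given, we assume $n\geq 3$ and use the following notation. The set $E\cong\Sigma\times[0,\infty)$ is a closed neighborhood of the end with $o\notin E$. The group $\Gamma=\pi_1(E)$ acts by deck transformations on the universal cover $\tilde E$. Finally, $\sigma$ is a ray from $o$ that tends to this end. Functions on $E$ are lifted to $\tilde E$ without change of notation.

\subsection{Algebraic Topology}
Let $Y\subset\inte E$ be a smooth, closed, connected hypersurface. Every loop in $E$ is homotopic into $\partial E$, so $Y$ separates $E$. We call $Y$ \emph{essential} if it separates $\partial E$ from infinity. An essential hypersurface meets $\sigma$.

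If $h:M\to[0,\infty)$ is smooth and proper and $c>\max_{\partial E}h$ is a regular value, then $h^{-1}(c)$ has odd intersection number with $\{z\}\times[0,\infty)$. Hence some component of $h^{-1}(c)\cap E$ is essential. The next lemma is our only use of tameness.

\begin{lemma}\label{essential}
The preimage $\tilde Y\subset\tilde E$ of an essential hypersurface $Y$ is connected.
\end{lemma}
\begin{proof}
Co-orient $Y$ towards infinity, and write $\tilde E=\tilde\Sigma\times[0,\infty)$. Each component of $\tilde Y$ projects properly to $\tilde\Sigma$. Its algebraic intersection number with $\{z\}\times[0,\infty)$ is therefore independent of $z$. The group $\Gamma$ permutes the components transitively, so this integer is the same for all of them. The sum over all components is $1$, so there is only one.
\end{proof}

\begin{lemma}\label{generation}
Let $Y$ be essential and let $\tilde y\in\tilde Y$. Suppose that $Y$ is covered by $L$ balls of radius $\eta$ centered on $Y$, and that $d(Y,\partial E)>3\eta$. Then $\Gamma$ is generated by the elements $\gamma$ for which there is a chain $\tilde y=z_0,z_1,\dots,z_m=\gamma\tilde y$ in $\tilde Y$ with $m\leq 2L+1$ and $d(z_{j-1},z_j)\leq2\eta$.
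\end{lemma}
\begin{proof}
Form a graph whose vertices are the lifts of the centers and the orbit of $\tilde y$. Join two vertices when their distance is at most $2\eta$. The graph is connected by Lemma~\ref{essential}, and $\Gamma$ acts on it with at most $L+1$ orbits of vertices. So $\Gamma$ is generated by the elements that move $\tilde y$ by at most $2L+1$ edges.
\end{proof}

We also need classical facts about Peano continua, that is, compact, connected, locally connected metric spaces.

\begin{theorem}[\cite{Claytor,Thomassen,Whyburn}]\label{plane}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item In a locally compact, locally connected metric space, each point has arbitrarily small neighborhoods that are Peano continua.
\item A nondegenerate connected subset without cut points of a Peano continuum lies in a Peano subcontinuum without cut points.
\item A Peano continuum without cut points embeds in $\bS^2$ if it contains no homeomorphic copy of $K_5$ or $K_{3,3}$.
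\item If $P\subset\bS^2$ is a nondegenerate Peano continuum without cut points, then the components of $\bS^2\setminus P$ are Jordan domains. For each $\delta>0$, only finitely many have diameter greater than $\delta$.
\end{enumerate}
\end{theorem}

\subsection{Riemannian Geometry}
We begin with the Margulis lemma, in the form we will use.

\begin{theorem}[{\cite[Theorem 1]{KW}}]\label{margulis}
There is $\eps_n\in(0,1)$ with the following property. Let $\tilde x\in\tilde E$ be a lift of $x$, and suppose $B(x,\rho)\subset E$. Then any subgroup of $\Gamma$ generated by elements with $d(\tilde x,\gamma\tilde x)<\eps_n\rho$ has a finitely generated nilpotent subgroup of index at most $C_n$. The same holds for the image of $\pi_1(B(x,\eps_n\rho))$ in $\Gamma$.
\end{theorem}

\subsubsection{The heat kernel}
Let $p_s(y,z)$ be the heat kernel of $M$, and define its entropy by
\[
\cN_s(y)=-\int_M p_s(y,z)\log p_s(y,z)\,dz .
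\]
The kernel satisfies two-sided Gaussian bounds, and its first derivatives satisfy Gaussian upper bounds \cite{LY}. Moreover, $|\nabla\log p_s|\leq C_n(s^{-1/2}+d(y,z)/s)$ by \cite{SZ}. These bounds justify the differentiations and integrations by parts below. Together with the Li--Yau inequality they give
\begin{equation}\label{entropy}
\big|\cN_s(y)-\log\vol B(y,\sqrt s)\big|\leq C_n,\qquad
0\leq\partial_s\cN_s(y)=\int_M|d_z\log p_s|^2p_s\,dz\leq\frac n{2s}.
\end{equation}
The heat semigroup of the Hodge Laplacian on 1-forms is self-adjoint and commutes with $d$. Since $\Ric\geq0$, its kernel $\vec p_s(z,y):T^*_yM\to T^*_zM$ has operator norm at most $p_s(y,z)$ \cite{HSU}.

If $\int_1^\infty t\,V(t)^{-1}dt<\infty$, then the Green's function $G=G(o,\cdot)$ satisfies \cite{LY}
\begin{equation}\label{green}
C_n^{-1}\int_r^\infty\frac{t\,dt}{V(t)}\leq G\leq C_n\int_r^\infty\frac{t\,dt}{V(t)}.
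\end{equation}

\subsubsection{$\RCD$ spaces}\label{rcd}
An \emph{asymptotic cone} of $M$ is a pointed measured Gromov--Hausdorff limit of $(M,d/R_i,\vol/V(R_i),o)$ with $R_i\to\infty$. It is a non-compact $\RCD(0,n)$ space. Heat kernels converge under such limits \cite{AHT}.

Let $(Z,d,\mu)$ be an $\RCD(K,N)$ space with $N<\infty$. Geodesics are always minimizing. We use the following facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} There is an integer $k$, the \emph{essential dimension}, such that at almost every point all measured tangent cones are $\bR^k$ with a multiple of Lebesgue measure \cite{MN,BS}. A point is \emph{regular} if all its tangent cones are isometric to $\bR^k$. No tangent cone is $\bR^l$ with $l>k$ \cite{Kitabeppu}. Hence $k$ is determined by the metric on any nonempty open set. If $k=1$ and $Z$ is non-compact, then $Z$ is a line or a half-line \cite{KL}.
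\item\label{R2} Geodesics do not branch. If $J$ is a compact interval in the interior of the domain of a geodesic $\gamma$, there are $C,\alpha,\rho_0>0$ such that
\[
d_{pGH}\big(B(\gamma(s),\rho),B(\gamma(t),\rho)\big)\leq C\rho|s-t|^\alpha
\]
for $s,t\in J$ and $\rho\leq\rho_0$ \cite{QDeng}.
\item\label{R3} Almost every pair of points is joined by a geodesic that extends past either endpoint and almost all of whose points are regular. This follows from the measure contraction property; see \cite{Ohta,QDeng}.
\item\label{R4} For each $z\in Z$ and $R>0$ there is $\rho>0$ such that every loop in $B(z,\rho)$ is contractible in $B(z,R)$ \cite{Wang}.
\item\label{R5} The isometry group of $Z$ is a Lie group \cite{GS,Sosa}.
\end{enumerate}

To apply these global statements to a cover of an annulus, we make the annulus complete by a time change, as in \cite{Sturm}.

\begin{lemma}\label{completion}
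Let $\phi:M\to[0,1]$ be smooth and compactly supported, with $|\nabla\phi|+|\Delta\phi|\leq C_n$. Let $U$ be a component of $\{\phi>0\}$. Then $(U,\phi^{-2}g,\phi^{-2}\vol_g)$ and all its connected covers are $\RCD(-C_n,n+1)$ spaces.
\end{lemma}
\begin{proof}
The metric $\hat g=\phi^{-2}g$ is complete because $\phi$ is Lipschitz and vanishes on $\partial U$. Put $u=-\log\phi$ and $f=(n-2)u$, so that the measure is $e^{-f}\vol_{\hat g}$. The formulas for a conformal change give
\[
\Ric_{\hat g}+\nabla^2_{\hat g}f-df\otimes df=\Ric_g-(\Delta u)\,g-(n-1)(n-2)\,du\otimes du .
\]
The right side is at least $-C_n\phi^{-2}g=-C_n\hat g$. The left side is the Bakry--\'Emery tensor of dimension $n+1$.
\end{proof}

\section{Proofs of Main Results}\label{proofs}

We first prove Theorems~\ref{growth} and~\ref{surface}. We then establish three propositions, one for each case of Theorem~\ref{main}, and deduce the corollaries.

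\subsection{Volume growth and dimension}
Set
\[
\cH(t)=\cN_t(o),\qquad F(t,s)=\int_M p_t(o,y)\,\cN_s(y)\,dy .
\]
On $\bR^n$ we have $\partial_tF=0$, and the next lemma is then Stam's inequality for Gaussians.

\begin{lemma}\label{stam}
For all $t,s>0$,
\[
(t+s)^2\,\cH'(t+s)\leq t^2\,\cH'(t)+s^2\,\partial_sF(t,s)+2ts\,\partial_tF(t,s).
\]
\end{lemma}
\begin{proof}
Let $q=p_t(o,\cdot)$, and let $\mathbb E$ be expectation for the probability measure $q(y)p_s(y,z)\,dy\,dz$. Define two covectors at $z$ by
\[
a=\frac{\vec p_s(z,y)\,d\log q(y)}{p_s(y,z)},\qquad b=d_z\log p_s(y,z).
\]
The heat semigroup commutes with $d$. So $a$ and $b$ have the same conditional expectation given $z$, namely $d_z\log p_{t+s}(o,z)$. By Jensen's inequality and \eqref{entropy}, for each $\lambda\in[0,1]$,
\[
\cH'(t+s)\leq\mathbb E\,|\lambda a+(1-\lambda)b|^2 .
\]
We have $\mathbb E|a|^2\leq\cH'(t)$ because $|\vec p_s|\leq p_s$, and $\mathbb E|b|^2=\partial_sF$ by \eqref{entropy}.

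For the cross term, fix $y$ and apply the commutation with $d$ to the function $\log p_s(y,\cdot)$. Since $\int d_yp_s(y,z)\,dz=0$, we get
\[
\int_M\vec p_s(y,z)\,d_z\log p_s(y,z)\,dz=\int_M d_yp_s(y,z)\,\log p_s(y,z)\,dz=-d\cN_s(y).
\]
By self-adjointness,
\[
\mathbb E\langle a,b\rangle=-\int_M\langle dq,d\cN_s\rangle=\int_M(\Delta q)\,\cN_s=\partial_tF .
\]
Now take $\lambda=t/(t+s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Let $\underline N$ be the lower limit in the statement. Fix $\tau\in(0,1)$ and let $\eps\in[\tau^2,1]$. Put $s=\eps t$ in Lemma~\ref{stam}, and divide by $s$. Since $t\frac{d}{dt}F(t,\eps t)=t\partial_tF+s\partial_sF$, we obtain
\[
s\,\partial_sF\leq 2t\frac d{dt}F(t,\eps t)-\frac1\eps\,t\frac d{dt}\Big[(1+\eps)\cH\big((1+\eps)t\big)-\cH(t)\Big].
\]
Integrate against $dt/t$ over $[1,T]$. Since $\cH$ is increasing, the bracket at $t=T$ is at least $\eps\cH(T)$. By \eqref{entropy}, volume comparison and the Gaussian bounds,
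\[
\cH(T)\geq\log V(\sqrt T)-C_n,\qquad F(T,\eps T)\leq F(T,T)\leq\log V(\sqrt T)+C_n .
\]
Therefore
\[
\int_1^T (s\,\partial_sF)(t,\eps t)\,\frac{dt}t\leq\log V(\sqrt T)+C(M,\tau).
\]
Now integrate against $d\eps/\eps$ over $[\tau^2,1]$. This gives
\begin{equation}\label{average}
\int_1^T\big[F(t,t)-F(t,\tau^2t)\big]\frac{dt}t\leq2\log(1/\tau)\,\log V(\sqrt T)+C(M,\tau).
\end{equation}

Let $M_t=(M,d/\sqrt t,\vol/V(\sqrt t),o)$. The closure $\mathcal K$ of $\{M_t:t\geq1\}$ is compact. For $(Z,d,\mu,o)\in\mathcal K$, define
\[
D_\tau(Z)=\int_Z p_1(o,y)\,\log\frac{\mu(B(y,1))}{\mu(B(y,\tau))}\,d\mu(y).
\]
The logarithm lies between $0$ and $n\log(1/\tau)$. Hence $D_\tau$ is continuous on $\mathcal K$, by the convergence of heat kernels. By \eqref{entropy}, $D_\tau(M_t)$ differs from $F(t,t)-F(t,\tau^2t)$ by at most $C_n$.

Choose $T_j\to\infty$ with $\log V(\sqrt{T_j})/\log\sqrt{T_j}\to\underline N$. Push forward the probability measure $dt/(t\log T_j)$ on $[1,T_j]$ by $t\mapsto M_t$. A subsequence of these measures converges to a probability measure $P$ supported on the asymptotic cones. Dividing \eqref{average} by $\log T_j$ gives
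\[
\int D_\tau\,dP\leq\underline N\log(1/\tau)+C_n\qquad\text{for every }\tau\in(0,1).
\]
Let $k(Z)$ be the essential dimension of $Z$. By \ref{R1}, $\log\mu(B(y,\tau))/\log\tau\to k(Z)$ as $\tau\to0$, for almost every $y$. By dominated convergence, first $D_\tau(Z)/\log(1/\tau)\to k(Z)$, and then $\int k\,dP\leq\underline N$. So some asymptotic cone has $k\leq\underline N$.
\end{proof}

\subsection{Two-dimensional $\RCD$ spaces}
In this subsection, $Z$ is an $\RCD(K,N)$ space of essential dimension two. Fix a sufficiently small absolute constant $\eps>0$. A \emph{chart} at $(x,\rho)$ is an $\eps\rho$-Gromov--Hausdorff approximation from $B(x,\rho)$ to $B(0,\rho)\subset\bR^2$ that sends $x$ to $0$.

A geodesic segment is \emph{good} if it extends as a geodesic past either endpoint and almost all of its points are regular. By \ref{R3}, almost every pair of points is joined by a good segment. Subsegments of good segments are good. By non-branching, two good segments meet in a connected set, so a finite union of good segments is a finite graph.

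By \ref{R2} and compactness, every point of a good segment is regular. Moreover, there is $\rho_0>0$ such that charts exist at $(x,\rho)$ for all $\rho\leq\rho_0$ and all $x$ in the segment or in a short prolongation of it.

\begin{lemma}\label{nocut}
If $U\subset Z$ is open and connected, then $U\setminus\{z\}$ is connected for every $z$.
\end{lemma}
\begin{proof}
Suppose not. Each component of $U\setminus\{z\}$ accumulates at $z$. Choose two points close to $z$, in different components, that are joined by a good segment. The segment lies in $U$, so it passes through $z$. Hence $z$ is regular, and there are charts at $(z,2^{-j})$ for all large $j$. In each chart, we can follow a path in a planar annulus by short geodesics. Doing so on consecutive scales joins the two points in $U\setminus\{z\}$, a contradiction.
\end{proof}

The key point is that a good segment has two sides, even though nothing is known about the local structure of $Z$ at points off the segment.

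\begin{lemma}\label{sides}
Let $e$ be a good segment and let $\gamma$ be a short prolongation of $e$ at both ends. There are a neighborhood $U$ of $e$ and a locally constant \emph{side function} $U\setminus\gamma\to\bZ_2$ with the following property. At each $x\in e$ and each small $\rho$, there is a chart in which $\gamma$ is close to the horizontal axis, and in which the side function is given by the sign of the height at all points of height at least $\rho/100$ in absolute value.
\end{lemma}
\begin{proof}
Since $\gamma$ is minimizing near each of its points, we can rotate each chart centered on $\gamma$ so that $\gamma$ follows the horizontal axis in the positive direction. The error is at most $\Psi\rho$, where $\Psi\to0$ as $\eps\to0$. Consider two such charts whose radii are comparable and whose centers are close relative to the radii. Up to a similar error, they differ by a horizontal translation, possibly composed with the reflection in the axis. The presence of a reflection defines a $\bZ_2$-cocycle on the parameter set $\gamma\times(0,\rho_0]$. This set is contractible, so we can choose the charts so that no reflection occurs.

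For $z\notin\gamma$ near $e$, let $x\in\gamma$ be a nearest point and let $\delta=d(z,\gamma)$. In the chart at $(x,10\delta)$, the height of $z$ is close to $\delta$ or to $-\delta$. Define the side of $z$ by this sign. By the compatibility of the charts, the side does not depend on the choices, is locally constant, and has the stated property.
\end{proof}

We say that a $\bZ_2$-valued function \emph{jumps} across $e$ if, near each interior point of $e$, it differs from the side function by a constant. Take the trivial double covers of $Z\setminus e$ and of a neighborhood of the open segment, and glue them by the side function. This gives a double cover of $Z\setminus\partial e$, and hence a homomorphism
\[
e^*:H_1(Z\setminus\partial e;\bZ_2)\to\bZ_2,
\]
which counts crossings of $e$.

\begin{lemma}\label{winding}
Let $\alpha$ and $\beta$ be good segments with a common endpoint $w$. For small $\rho$, the homomorphisms $\alpha^*$ and $\beta^*$ are equal and nonzero on $H_1(B(w,\rho)\setminus\{w\};\bZ_2)$.
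\end{lemma}
\begin{proof}
Call a loop in $B(w,2\rho)\setminus\{w\}$ \emph{short} if its diameter is at most one tenth of its distance from $w$. A short loop that meets $\alpha$ lies in the neighborhood $U$ of Lemma~\ref{sides}, and it misses the prolongation of $\alpha$ past $w$. Hence $\alpha^*$ vanishes on short loops, and so does $\beta^*$.

Let $c_0$ be a geodesic polygon with very short sides that follows the circle of radius $\rho/2$ in a chart at $(w,10\rho)$. We claim that every loop in $B(w,\rho)\setminus\{w\}$ is homologous to a multiple of $c_0$ plus a sum of short loops. Replace the loop by a polygon whose sides are very short compared with their distance from $w$. Using the chart at the relevant scale, push the part in the innermost dyadic annulus radially into the next annulus. After finitely many steps the loop lies in the outermost annulus. There it is homotopic, in the chart, to a multiple of the circle. Subdivide each of these planar homotopies into small triangles, transfer the vertices to $Z$, and join them by geodesics. The triangles become short loops, which proves the claim.

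In the chart, $\alpha$ is close to a ray from the origin. The polygon $c_0$ comes near this ray along a single arc, which runs from one side of $\alpha$ to the other by Lemma~\ref{sides}. So $\alpha^*(c_0)=1$, and likewise $\beta^*(c_0)=1$.
\end{proof}

\begin{lemma}\label{kuratowski}
Let $B\subset Z$ be an open ball in which every loop is contractible in $Z$. Then $B$ contains no homeomorphic copy of $K_{3,3}$ or $K_5$.
\end{lemma}
\begin{proof}
Suppose $B$ contains $K_5$. By Lemma~\ref{nocut}, close to a vertex there is an arc that joins two different edges and otherwise misses the graph. The enlarged graph contains a subdivision of $K_{3,3}$. So it suffices to treat $K_{3,3}$.

Approximate the edges of $K_{3,3}$ by polygonal paths through generic points, so that all sides are good. Their union is a finite graph that has $K_{3,3}$ as a minor. Since $K_{3,3}$ is trivalent, this graph contains a subdivision of $K_{3,3}$. We may thus assume that the given graph is a union of good segments. We call the endpoints of these segments \emph{corners}.

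Let $c$ be a cycle in the graph. The sum of the double covers associated with the sides of $c$ is defined away from the corners. By Lemma~\ref{winding}, it extends over the corners. By the hypothesis on $B$, it is trivial over $B$. Hence there is a locally constant function $B\setminus c\to\bZ_2$ that jumps across every side of $c$.

View $K_{3,3}$ as a hexagon with its three long diagonals. Let $t_0$ be the function associated with the hexagon. It is constant on each open diagonal, so it takes the same value on two of them, say $e_0$ and $f$. The endpoints of $e_0$ divide the hexagon into two arcs $e_1$ and $e_2$, and $f$ joins an interior point of $e_1$ to an interior point of $e_2$. Let $t_1$ and $t_2$ be the functions associated with the cycles $e_0\cup e_2$ and $e_0\cup e_1$. Add constants so that $t_j=0$ on the open arc $e_j$ for $j=0,1,2$. Then all three functions vanish on the open diagonal $f$.

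Exactly two of the three functions jump across each side of $e_0\cup e_1\cup e_2$. So $t_0+t_1+t_2$ extends to a locally constant function on $B$ minus the corners. This set is connected by Lemma~\ref{nocut}, and the sum vanishes on $f$. Therefore $t_0+t_1+t_2\equiv0$.

Now consider the product $t_1t_2$. It vanishes near the open arcs $e_1$ and $e_2$, so it extends to a locally constant function on $B\setminus e_0$. Near the open arc $e_0$ we have $t_0=0$, so there $t_1=t_2$ and $t_1t_2=t_1$. Thus $t_1t_2$ jumps across the sides of $e_0$. Let $w$ be an endpoint of $e_0$, and let $\alpha$ be the side of $e_0$ that ends at $w$. We have shown that $\alpha^*$ vanishes on a small punctured ball about $w$. This contradicts Lemma~\ref{winding}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Let $z\in Z$. By \ref{R4}, $z$ lies in a ball $B$ as in Lemma~\ref{kuratowski}. By Theorem~\ref{plane}(a), (b) and Lemma~\ref{nocut}, $z$ has a neighborhood $P\subset B$ that is a Peano continuum without cut points. By Lemma~\ref{kuratowski} and Theorem~\ref{plane}(c), we may regard $P$ as a subset of $\bS^2$.

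Choose $R$ with $\overline{B(z,R)}\subsetneq P$, and let $\rho$ be given by \ref{R4}. No component $D$ of $\bS^2\setminus P$ has $\partial D\subset B(z,\rho)$. Indeed, a null-homotopy of the Jordan curve $\partial D$ in $B(z,R)$ would cover the whole disk $\bS^2\setminus D$, which contains $P$. By Theorem~\ref{plane}(d), a small neighborhood of $z$ in $\bS^2$ therefore meets only finitely many components, and we may assume that each has $z$ on its boundary.

There cannot be two such components. Otherwise there is an arc through $z$ that runs from one of them to the other and meets $P$ only at $z$. Near $z$ this arc separates the two branches of the boundary of either component, which contradicts Lemma~\ref{nocut}. If there is no such component, then $z$ has a neighborhood in $P$ homeomorphic to $\bR^2$. If there is exactly one, the Schoenflies theorem gives a neighborhood homeomorphic to a closed half-plane.
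\end{proof}

\subsection{The fundamental group of a tame end}
We return to the notation of Section~\ref{prelims}.

\begin{prop}\label{dimone}
If some asymptotic cone of $M$ has essential dimension one, then $\Gamma$ has a finitely generated nilpotent subgroup of index at most $C_n$.
\end{prop}
\begin{proof}
Let $R_i$ be the corresponding scales. Choose essential hypersurfaces $Y_i\subset\{|r-R_i|<1\}$. By \ref{R1}, the unit sphere about the base point of the cone has at most two points. Since $Y_i$ is connected, its diameter in $M$ is $o(R_i)$. So for large $i$ it lies in $B(y_i,\eps_nR_i/2)$, where $y_i\in Y_i$ and $B(y_i,R_i/2)\subset E$. By Lemma~\ref{essential}, the fundamental group of the smaller ball maps onto $\Gamma$. Apply Theorem~\ref{margulis}.
\end{proof}

\begin{prop}\label{dimtwo}
If some asymptotic cone of $M$ has essential dimension two, then the conclusion of Theorem~\ref{main} holds.
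\end{prop}
\begin{proof}
Let $R_i$ be the corresponding scales. We work with the metrics $R_i^{-2}g$, and put $r_i=r/R_i$ and $x_i=\sigma(5R_i)$. We pass to subsequences freely.

Take Cheeger--Colding cut-off functions $\phi_i$ \cite{CC} that equal $1$ on $\{2\leq r_i\leq8\}$, are supported in $\{1<r_i<9\}$, and satisfy $|\nabla\phi_i|+|\Delta\phi_i|\leq C_n$. Let $U_i$ be the component of $\{\phi_i>0\}$ that contains $x_i$, with the structure from Lemma~\ref{completion}. Let $\tilde U_i$ be its preimage in $\tilde E$, and let $\tilde x_i$ be a lift of $x_i$.

Any essential hypersurface in $\{4<r_i<6\}$ meets $\sigma$ and is covered by $C(n,\eta)$ balls of radius $\eta$. It therefore lies in $U_i$, within a bounded distance of $x_i$. By Lemmas~\ref{essential} and~\ref{generation}, $\tilde U_i$ is connected, and $\Gamma$ has a symmetric generating set $S_i$ that moves $\tilde x_i$ a bounded distance.

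By equivariant compactness \cite{FY}, we have $(\tilde U_i,\tilde x_i,\Gamma)\to(\Omega,\tilde x,\mathsf G)$ and $U_i\to Z=\Omega/\mathsf G$. Both $\Omega$ and $Z$ are $\RCD(-C_n,n+1)$ spaces. An open subset of $Z$ is isometric to an open subset of the asymptotic cone, so $Z$ has essential dimension two.

\smallskip
\noindent\emph{Step 1. Dividing by short loops.} We follow Fukaya--Yamaguchi \cite{FY}. By \ref{R5}, the identity component $\mathsf G^\circ$ is open in $\mathsf G$. Choose $\delta<\eps_n$ so that $\mathsf G^\circ$ contains every element that moves each point of $B(\tilde x,1/\delta)$ by at most $\delta$. Let $W_i\subset\Gamma$ consist of the elements that move each point of $B(\tilde x_i,1/\delta)$ by less than $\delta$, and let $\Gamma_i=\langle W_i\rangle$.

Limits of elements of $W_i$ lie in $\mathsf G^\circ$. Conversely, each element of $\mathsf G^\circ$ is a product of elements arbitrarily close to the identity. So any sequence $\gamma_i\in\Gamma$ that converges to an element of $\mathsf G^\circ$ eventually lies in $\Gamma_i$. Applying this to conjugates of $W_i$ by $S_i$, we see that $\Gamma_i$ is normal in $\Gamma$ for large $i$.

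Let $(\tilde U_i/\Gamma_i,\bar x_i,\Gamma/\Gamma_i)\to(\bar Z,\bar x,\bar{\mathsf G})$. Then $\bar Z$ is an $\RCD(-C_n,n+1)$ space and $\bar Z/\bar{\mathsf G}=Z$. It is the quotient of $\Omega$ by the limit of the groups $\Gamma_i$, which contains $\mathsf G^\circ$. Each element of $\bar{\mathsf G}$ is induced by an element of $\mathsf G$, so $\bar{\mathsf G}$ is countable. Being a closed group of isometries, it is discrete and acts properly.

By non-branching, a nontrivial isometry of $\bar Z$ fixes no open set pointwise. So $\bar Z\to Z$ is a local isometry on some nonempty open set, and $\bar Z$ has essential dimension two. By Theorem~\ref{surface}, $\bar Z$ is a surface. Finite groups of homeomorphisms of a surface are locally linear (see \cite{CK}), so $\bar Z/\bar{\mathsf G}$ is a 2-orbifold. We may thus give $\bar Z$ an invariant smooth structure and an invariant smooth Riemannian metric. Distances will still refer to the limit metric.

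\smallskip
\noindent\emph{Step 2. A one-dimensional cross-section.} The functions $r_i$ converge to a function $r_\infty$ on $Z$. By volume comparison, the set $\{3\leq r_\infty\leq7\}$ is compact. Choose a continuous function $h$ on $Z$ such that $h-r_\infty$ is supported in $\{3<r_\infty<7\}$, $|h-r_\infty|<1/2$, and the lift $\bar h$ to $\bar Z$ is smooth on $\{4<r_\infty<6\}$. Let $c\in(4.9,5.1)$ be a regular value of $\bar h$ and of $\bar h|_{\partial\bar Z}$. Then $\bar h^{-1}(c)$ is a properly embedded invariant 1-manifold with compact quotient. Choose $\eta\in(0,1/10)$ so that its components are more than $2\eta$ apart.

Choose smooth functions $h_i\geq 0$ on $M$, with $|h_i-r_i|<0.6$, that converge to $h$ on bounded subsets of $U_i$. Choose regular values $c_i\to c$, and let $Y_i$ be an essential component of $h_i^{-1}(c_i)$. As noted above, $Y_i$ stays within a bounded distance of $x_i$. Apply Lemma~\ref{generation} to $Y_i$ with radius $\eta$ and a base point on the lift of $\sigma$ through $\tilde x_i$. Call the resulting generating set $T_i$.

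In $\bar Z$, the base points converge to a point in some component $\mathcal C$ of $\bar h^{-1}(c)$. The chains in Lemma~\ref{generation} have bounded length, so they converge to chains in $\bar h^{-1}(c)$ with steps at most $2\eta$. These chains stay in $\mathcal C$. Hence every limit in $\bar{\mathsf G}$ of elements of $T_i$ lies in the stabilizer $\mathsf H$ of $\mathcal C$.

An element that fixes $\mathcal C$ pointwise also preserves $d\bar h$. It has trivial differential along $\mathcal C$, so it is the identity. Thus $\mathsf H$ acts faithfully and properly by isometries on a connected Riemannian 1-manifold, and so it is cyclic or dihedral.

\smallskip
\noindent\emph{Step 3. Returning to $\Gamma$.} Choose $\delta'<\eps_n$ so that only the identity of $\bar{\mathsf G}$ moves each point of $B(\bar x,1/\delta')$ by at most $\delta'$. Let $\Lambda_i\subset\Gamma/\Gamma_i$ consist of the elements that move each point of $B(\bar x_i,1/\delta')$ by less than $\delta'$. A sequence eventually lies in $\Lambda_i$ if and only if it converges to the identity. So for large $i$, $\Lambda_i$ is a subgroup and is normalized by $S_i$.

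Let $\Gamma_0\lhd\Gamma$ be the preimage of $\Lambda_i$. It is generated by elements that move $\tilde x_i$ by less than $\eps_n$. Hence it satisfies (i), by Theorem~\ref{margulis}.

Finally, take a finite presentation of $\mathsf H$ and approximate its generators by elements of $\Gamma$. The relators then converge to the identity, so for large $i$ we get a homomorphism $\mathsf H\to\Gamma/\Gamma_0$. The sets $T_i$ have only finitely many limit points in $\bar{\mathsf G}$, all of which lie in $\mathsf H$. So for large $i$ the image contains the image of $T_i$, and the homomorphism is onto. A quotient of a cyclic or dihedral group is cyclic or dihedral, which proves (ii).
\end{proof}

For the last case, put
\[
\beta=\frac{n-2}{n-1},\qquad \nu=3-\frac1{2(n-1)} .
\]
Then $(\nu-2)/\beta=1+\theta$ with $\theta>0$.

\begin{prop}\label{fast}
If $V(t)/t^{\nu}\to\infty$, then $\Gamma$ has a finitely generated nilpotent subgroup of index at most $C_n$.
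\end{prop}
\begin{proof}
Let $\mathcal D_R\subset\tilde E$ be the preimage of $\inte E\cap\{r<R\}$, and let $E'=\Sigma\times[1,\infty)\subset E$.

\smallskip
\noindent\emph{Step 1. A gradient estimate.} We claim that for large $R$, every harmonic function $u:\mathcal D_R\to[0,1]$ satisfies
\begin{equation}\label{gradient}
|\nabla u|\leq C_M\,r^{-1-\theta}+A_n/R\qquad\text{over }E'\cap\{r\leq R/2\},
\end{equation}
where $A_n$ depends only on $n$ and $C_M$ is independent of $R$ and $u$.

By the Cheng--Yau estimate \cite{CY}, $|\nabla u|\leq C_M$ over $E'\cap\{r\leq R/2\}$, and $|\nabla u|\leq C_n/R$ over $\{r=R/2\}$. By Bochner's formula and Yau's refined Kato inequality, $|\nabla u|^\beta$ is subharmonic. Hence
\[
|\nabla u|^\beta\leq C_MG+(C_n/R)^\beta .
\]
Indeed, this holds on the boundary of the region. The maximum principle applies to bounded functions there, because Brownian motion leaves the preimage of a compact set almost surely. Since $G\leq C_Mr^{2-\nu}$ by \eqref{green}, the claim follows.

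\smallskip
\noindent\emph{Step 2. Where Brownian motion exits.} There are arbitrarily large $\rho$ such that $V(t)/t^\nu\geq V(\rho)/\rho^\nu$ for all $t\geq\rho$. For such $\rho$, \eqref{green} shows that Brownian motion on $M$ started at $x$ ever reaches $\{r\leq\rho\}$ with probability at most
\[
G(x)\big/\min_{r=\rho}G\leq C_n\big(\rho/r(x)\big)^{\nu-2}.
\]
Fix $\Lambda\geq2$, depending only on $n$, so that this is at most $1/20$ when $r(x)=\Lambda\rho$. Fix $\delta\leq1/4$, depending only on $n$, with $A_n\delta\leq1/10$. Put $x=\sigma(\Lambda\rho)$ and $R=\Lambda\rho/\delta$, and let $\tilde x$ be a lift of $x$.

Call a chain of points in $\tilde E$ \emph{admissible} if it lies in $\{r\geq\rho\}$ and its steps have length at most $\rho/4$. Run Brownian motion from $\tilde x$, and mark its position each time it has moved a distance $\rho/4$ from the previous mark. Consider the steps that begin before it leaves $\{\rho<r<R\}$.

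Each step has conditional expected duration at least $C_n^{-1}\rho^2$, because $\Delta d^2\leq2n$. All these steps end before the projected motion leaves $B(o,2R)$. The expected exit time from that ball is at most $C_nR^2$, because $d=d(\sigma(4R),\cdot)$ satisfies $\Delta d^{-n}\geq2n\,d^{-n-2}$. So the expected number of steps is at most $C_n(R/\rho)^2$, which depends only on $n$.

By Markov's inequality there is $L=L(n)$ with the following property. Let $\mathcal B$ be the set of points of $\{r=R\}\subset\tilde E$ that can be reached from $\tilde x$ by an admissible chain of at most $L$ steps. Then Brownian motion from $\tilde x$ first leaves $\mathcal D_R$ through $\mathcal B$ with probability at least $9/10$.

Let $Q$ be the set of points that can be reached from $\tilde x$ by an admissible chain of at most $2L$ steps. Applying volume comparison one step at a time, we can cover $Q$ by $K=K(n)$ sets of diameter less than $\eps_n\rho$.

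\smallskip
\noindent\emph{Step 3. Counting cosets.} Let $u$ be the harmonic measure of $\mathcal B$ in $\mathcal D_R$, so that $u(\tilde x)\geq9/10$. Take an essential hypersurface $Y\subset\{|r-\sqrt R|<1\}$. Let $\tilde y\in\tilde Y$ lie on the lift of $\sigma$ through $\tilde x$. Apply Lemma~\ref{generation} with $\eta=\sqrt R/100$. We obtain a symmetric generating set $S\ni1$ such that, for each $s\in S$, the point $s\tilde y$ is joined to $\tilde y$ by a path of length at most $C_n\sqrt R$ in $\{\sqrt R/2\leq r\leq2\sqrt R\}$.

The estimate \eqref{gradient} is invariant under $\Gamma$. Hence, for every $\gamma\in S^K$,
\[
|u(\gamma\tilde y)-u(\tilde y)|\leq KC_n\big(C_MR^{-\theta/2}+A_nR^{-1/2}\big).
\]
Integrating \eqref{gradient} along the lifts of $\sigma$ gives, for every $\gamma\in\Gamma$,
\[
|u(\gamma\tilde x)-u(\gamma\tilde y)|\leq C_MR^{-\theta/2}+A_n\delta .
\]
For large $\rho$ it follows that $u(\gamma\tilde x)\geq9/10-1/4$ for all $\gamma\in S^K$. On the other hand, Brownian motion from $\gamma\tilde x$ exits through $\gamma\mathcal B$ with probability at least $9/10$. So $\mathcal B$ meets $\gamma\mathcal B$, and therefore $\gamma\tilde x\in Q$.

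Let $\Gamma'$ be generated by the elements that move $\tilde x$ by less than $\eps_n\rho$. By the covering of $Q$, the set $S^K$ meets at most $K$ left cosets of $\Gamma'$. If the index of $\Gamma'$ exceeded $K$, then $S^K$ would meet at least $K+1$ cosets, since $S$ generates $\Gamma$. So $[\Gamma:\Gamma']\leq K$, and Theorem~\ref{margulis} applies to $\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Asymptotic cones are non-compact, so their essential dimension is at least one. If some cone has essential dimension one or two, apply Proposition~\ref{dimone} or Proposition~\ref{dimtwo}. Otherwise Theorem~\ref{growth} gives $\liminf\log V(t)/\log t\geq3>\nu$, and Proposition~\ref{fast} applies. In the first and last cases we take $\Gamma_0=\Gamma$.
\end{proof}

\subsection{Contractible manifolds}

\begin{proof}[Proof of Corollary~\ref{contractible}]
By Poincar\'e--Lefschetz duality, $\partial X$ is a homology sphere, so $\Gamma=\pi_1(\partial X)$ is perfect. Cyclic and dihedral groups are solvable, so $\Gamma=\Gamma_0$ in Theorem~\ref{main}. If $\Gamma$ has no proper subgroup of index at most $C(n)$, then it is nilpotent and perfect, hence trivial. Then $M$ is simply connected at infinity. The conclusion follows from \cite{Stallings} for $n\geq5$ and from \cite{Freedman} for $n=4$. For $n=3$ it follows from \cite{Liu}.
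\end{proof}

\begin{proof}[Proof of Corollary~\ref{lowdim}]
The boundary $\Sigma=\partial X$ is a homology sphere with $\pi_2(\Sigma)\cong\pi_3(X,\partial X)=0$. Its fundamental group $\Gamma$ is perfect, and it is virtually nilpotent by Corollary~\ref{contractible}. By \cite{Stallings}, it suffices to show that $\Gamma=1$. Let $\Gamma_1\lhd\Gamma$ be torsion-free, nilpotent and of finite index, and let $h$ be its Hirsch length.

\smallskip
\noindent\textsc{Case 1:} $n=5$ or $n=7$. Let $\Gamma'\leq\Gamma_1$ have finite index $m$ in $\Gamma$, and let $\Sigma'$ be the corresponding cover. Since $\pi_2(\Sigma)=0$, we have $b_2(\Sigma')=b_2(\Gamma')\leq\binom h2$. By Poincar\'e duality,
\[
2m=\chi(\Sigma')\leq2+2\tbinom h2 .
\]
If $h>0$, then $m$ can be arbitrarily large, which is impossible. So $h=0$, and taking $\Gamma'=1$ gives $|\Gamma|=1$.

\smallskip
\noindent\textsc{Case 2:} $n=6$. If $\Gamma$ is finite, then $\tilde\Sigma$ is a homotopy 5-sphere, and $\Gamma=1$ by Sjerve \cite{Sjerve}. Suppose that $\Gamma$ is infinite. The finite perfect group $\Gamma/\Gamma_1$ acts on $W=H_1(\Gamma_1;\bQ)\neq0$, and it has no invariant vectors because $b_1(\Gamma)=0$. Finite subgroups of $\mathrm{GL}_3(\bQ)$ are solvable. So every irreducible summand of $W$ has dimension at least four, and $h\geq4$.

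By duality, $H_{5-i}(\tilde\Sigma)=H^i(\Gamma;\bZ\Gamma)=0$ for $i\leq2$. Thus $\Sigma$ is aspherical, $\Gamma$ is torsion-free, $h=5$, and $W$ is irreducible of dimension four or five.

If $\dim W=5$, then $\Gamma$ is a Bieberbach group whose rational holonomy representation is irreducible. This contradicts Hiss--Szczepa\'nski \cite{HS}. If $\dim W=4$, then the commutator in $\Gamma_1$ defines a nonzero invariant alternating form on $W$. It is nondegenerate by irreducibility. The image of $\Gamma/\Gamma_1$ is then conjugate to a nontrivial finite perfect subgroup of $\mathrm U(2)$, that is, to the binary icosahedral group. Its character on $\bR^4$ is irrational, which is again a contradiction.
\end{proof}

\end{document}
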